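\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}
\newcommand{\C}{{\bf C}}
\newcommand{\CP}{{\bf CP}^1}
\newcommand{\HH}{{\bf H}}
\newcommand{\M}{{\cal M}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}

\title{On the functional equation $f(p(z))=g(q(z))$ in a domain,\\ and the structure of algebraic equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p,q$ be arbitrary nonconstant maps of compact Riemann surfaces. We prove that if $f\circ p=g\circ q$ has a nonconstant meromorphic solution in a finitely connected invariant domain, then the pair $p,q$ either comes from a Kleinian surface group or is free, which means that its Galois group acts properly on a tree. This follows from a splitting theorem for finitely generated algebraic equivalence relations on curves. The same theorem shows that every such relation without periodic critical points is an amalgam of finite, M\"obius, affine and Hecke relations.
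\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection{Motivation}

Answering a question of Flatto, Lysenko \cite{Ly} determined the pairs of generalized polynomials $p,q$ for which the equation
\begin{equation}\label{eq}
f\circ p=g\circ q
\end{equation}
has a nonconstant meromorphic solution but no rational one. All these pairs come from discrete groups of motions of the plane. He also proposed a wider point of view: an equivalence relation which is a union of algebraic curves and has an invariant meromorphic function should be studied as a generalized discrete group.

In domains other than the plane such objects are far more abundant than groups. Bullett and Penrose \cite{BP1} found a relation that acts as the modular group on a disk and as a quadratic map on its complement, and they developed a theory of regular sets \cite{BP2}. Bullett \cite{Bu} extended Klein's combination theorem to the relations $p(x)=p(x')$. Many more matings of maps with groups are now known; see \cite{MM,BLR,LMM}. In most of this work a relation is constructed from given ingredients. The converse statements that we know, such as \cite[Theorem B]{BLR}, assume that the dynamics is that of a prescribed mating.

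For Kleinian groups with an invariant domain there is a general converse to the combination theorems, due to Maskit \cite[Chapter X]{Ma}. Our goal is a structure theory of this kind for algebraic equivalence relations.

\subsection{Formulation of the problem}

Let $p:X\to Y$ and $q:X\to Z$ be nonconstant holomorphic maps of compact Riemann surfaces. Let $\Omega\subset X$ be a nonempty open set with $p^{-1}(p(\Omega))=\Omega=q^{-1}(q(\Omega))$. A {\em solution in $\Omega$} is a pair of meromorphic functions on $p(\Omega)$ and $q(\Omega)$ that satisfy (\ref{eq}) and are nonconstant on every component. Nothing is assumed about the ramification of $p,q$ or the boundary behavior of $f,g$. The problem is to describe the pairs $p,q$ that have a solution.

We say that $\Omega$ is {\em of finite type} if it has finitely many components and each has a finitely generated fundamental group. The plane, which occurs in \cite{Ly}, and the disk, which occurs in matings, are the basic examples.

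\subsection{Main result}

There are two sources of examples.

\begin{example}\label{ex1}
Let a Kleinian group $\Gamma$ with nonempty region of discontinuity be generated by finite subgroups $A_p,A_q$, and let $A\subset A_p\cap A_q$. Automorphic functions give solutions for the pair $\CP/A_p\leftarrow\CP/A\to\CP/A_q$. They also give solutions for any pair $Y\leftarrow X\to Z$ that maps to this one by three nonconstant maps forming a commutative diagram.
\end{example}

\begin{example}\label{ex2}
A {\em graph of curves} is a finite connected graph with a compact Riemann surface on each vertex and each edge, and nonconstant maps from each edge surface to the surfaces at its two ends. A generic point of a vertex surface can be moved along an edge: lift it to the edge surface and project it to the other end. A sequence of moves is reduced if no move undoes the previous one. The graph is {\em free} if no nonempty reduced sequence returns to its initial vertex as the identity germ. For the matings of \cite{BLR,LMM} with triangle groups, the graph $Y\leftarrow X\to Z$ is free, and there are solutions in a disk.
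\end{example}

Our main result is that {\em a pair with a solution in an open set of finite type either generates a relation induced by a free graph of curves, or is as in Example \ref{ex1} with $\Gamma$ virtually a closed surface group}. In particular, a closed surface group cannot be mated with a map on an invariant disk (Corollary \ref{c1}).

We also obtain decompositions for arbitrary $\Omega$, and for relations with no invariant function at all. These require a condition on critical points. The case of an open set of infinite type together with a periodic critical point whose class is infinite is not settled here.

\subsection{Organization}

Section \ref{s1} states the results for general algebraic equivalence relations, and Section \ref{s2} translates them into Galois theory. In Section \ref{s3} we show that a nonperiodic critical point cuts the orbit graph along finitely many edges, and we split the relation along these cuts. The pieces are uniformized in Section \ref{s4}. The main result is proved in Section \ref{s5}. Two group-theoretic lemmas used on the way are proved in Section \ref{s6}.

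The Galois group of a relation appears in \cite{PS,Ly}, and its orbit graph in \cite{Kr}. Viewing ramification as an almost invariant set is analogous to the use of exceptional divisors for birational groups in \cite{CC}.

\subsection{Conventions}

Compact Riemann surfaces are connected, $\M(X)$ is the field of meromorphic functions on $X$, and $\HH$ is the upper half-plane. A curve in $X\times X$ is an irreducible algebraic curve that is not a fibre of either projection. A closed surface group is the fundamental group of a closed orientable surface of genus at least $1$. Groups act on trees without inversions.

\section{Formulation of results}\label{s1}

Throughout, $R$ is the equivalence relation on a compact Riemann surface $X$ generated by finitely many curves $C_1,\dots,C_r\subset X\times X$. For a pair $p,q$ these are the components of $\{p(x)=p(x')\}$ and $\{q(x)=q(x')\}$.

\begin{definition}
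A point $x\in X$ is {\em critical} if it is a critical value of one of the two projections of the normalization of some $C_i$. It is {\em periodic} if infinitely many curves contained in $R$ pass through $(x,x)$. The relation $R$ is {\em discrete on} a nonempty open set $\Omega$ if $\Omega$ is a union of classes and carries a meromorphic function $F$ that is constant on classes and nonconstant on every component.
\end{definition}

Periodicity depends only on the class of a point. For a pair $p,q$, every critical point of $R$ is equivalent to a critical point of $p$ or $q$, and discreteness on $\Omega$ means that (\ref{eq}) has a solution in $\Omega$.

Let $K=\M(X)$, let $\bar K$ be an algebraic closure, and let $U=\Gal(\bar K/K)$. The group $\Aut(\bar K/\C)$ is locally compact, and $U$ is a compact open subgroup. The fixed field $K_W$ of any compact open subgroup $W$ is the function field of a compact Riemann surface $X_W$. Each curve $C_i$ corresponds to a double coset $Ua_iU$. The {\em Galois group} of $R$ is
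$$G=\langle U,a_1,\dots,a_r\rangle .$$
For a pair $p,q$ it is generated by $\Gal(\bar K/\M(Y))$ and $\Gal(\bar K/\M(Z))$. Conversely, a compactly generated open subgroup $H\subset G$ defines a relation on $X_W$ for each compact open $W\subset H$. A union of classes $\Omega\subset X$ determines a subset $\Omega_W\subset X_W$. Details are in Section \ref{s2}. We call $R$ {\em finite} if $G$ is compact. This means that $R$ has a nonconstant rational invariant.

\begin{definition}
A {\em splitting} of $R$ is an action of $G$ on a tree with finitely many orbits of edges and with compact open edge stabilizers. The vertex stabilizers are the {\em pieces}. The relation is {\em free} if it has a splitting whose pieces are all compact. It is {\em Kleinian} if $G$ has a compact open normal subgroup $N$ such that $X_N=\CP$ and $G/N$ is an infinite Kleinian group with nonempty region of discontinuity.
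\end{definition}

\begin{remark}
A splitting presents $G$ as the fundamental group of a finite graph of groups. So $R$ is obtained by gluing the relations of the pieces along finite coverings, with no further identities. If $R$ is free, the surfaces of the vertex and edge stabilizers form a free graph of curves, whose reduced sequences of moves are the geodesics of the tree. Since $U$ fixes a vertex, $R$ is the pull-back of the relation of this graph under a map from $X$ to a vertex surface. If $R$ is Kleinian and comes from a pair $p,q$, we are in Example \ref{ex1}: take for $A,A_p,A_q$ the images in $G/N$ of the Galois groups over $K,\M(Y),\M(Z)$.
\end{remark}

\begin{theorem}\label{t1}
Suppose that $R$ is discrete on an open set of finite type. Then there is an alternative:
\begin{enumerate}
\item $R$ is free;
\item $R$ is Kleinian, and the Kleinian group is virtually a closed surface group.
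\end{enumerate}
\end{theorem}

The next theorem does not assume discreteness.

\begin{definition}
A noncompact piece $H$ is {\em homogeneous} if the following holds for some compact open $W\subset H$. The complement of a finite union of classes in $X_W$ is a quotient $\Delta\backslash D$, where $D$ is $\CP$, $\C$ or $\HH$ and $\Delta$ acts freely. The classes in this complement are the images of the orbits of a group $\Lambda\subset\Aut D$ that contains and commensurates $\Delta$.
\end{definition}

There are three kinds of homogeneous pieces.
\begin{itemize}
\item {\em M\"obius:} $\Delta=1$ and $\Lambda\subset PGL_2(\C)$.
\item {\em Affine:} $\Delta\backslash D$ is $\C^*$ or a torus, and $\Lambda$ consists of affine maps whose linear parts preserve ${\bf Q}\Delta$.
\item {\em Hecke:} $\Delta$ is a Fuchsian lattice of infinite index in its commensurator. It is then arithmetic by a theorem of Margulis \cite[Chapter IX]{Mar}; compare \cite{Mo}.
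\end{itemize}

\begin{theorem}\label{t2}
Suppose that every periodic critical point of $R$ has a finite class. Then $R$ has a splitting in which each piece is compact or homogeneous. If moreover $R$ is discrete on some open set, of any topological type, then each piece is compact or Kleinian.
\end{theorem}

A point of an open set on which $R$ is discrete is never periodic. So in the last assertion the hypothesis concerns only the critical points outside this set. Both theorems are deduced from the following one.

\begin{definition}
A piece $H$ is {\em \'etale over $\Omega$} if there is a compact open $W\subset H$ such that, for every curve of the relation defined by $H$ on $X_W$, both projections of its normalization are unramified over $\Omega_W$.
\end{definition}

\begin{theorem}\label{t3}
Let $\Omega\subset X$ be an open union of classes containing no periodic critical point. Then $R$ has a splitting in which each piece is compact or \'etale over $\Omega$.
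\end{theorem}

Here are three applications of Theorem \ref{t1} and its proof.

\begin{corollary}\label{c1}
Let $\Omega$ be a union of classes, and suppose that a conformal isomorphism $\Omega\to\HH$ takes $R|_\Omega$ to the orbit relation of a cocompact Fuchsian group. Then $R$ is Kleinian.
\end{corollary}

\begin{corollary}\label{c2}
Let $p_i:X\to Y_i$, $1\le i\le r$, satisfy $\M(Y_i)\cap\M(Y_j)\ne\C$ for all $i,j$. Suppose that $f_1\circ p_1=\dots=f_r\circ p_r$ has a solution in an open set of finite type. Then either it has a nonconstant rational solution, or the relation generated by the $p_i$ is Kleinian.
\end{corollary}

\begin{corollary}\label{c3}
Suppose that $R$ is discrete on an open set of finite type and that $G$ contains no discrete nonabelian free subgroup. Then $R$ is finite, or is Kleinian with a virtually abelian group, or is the pull-back of the grand orbit relation of a rational function of degree at least $2$.
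\end{corollary}

\begin{remark}
The hypothesis of the first assertion of Theorem \ref{t2} cannot be dropped. Let $R$ be generated on $\CP$ by $z'=z+1$, $z'=2z$ and $z'^2=z^2+1$, and put $w=z^2$. Then $G$ is generated by two subgroups, which are extensions of $\langle z+1,2z\rangle$ and $\langle w+1,4w\rangle$ by compact groups. Both are one-ended and their intersection is noncompact. So in any splitting they fix the same vertex, and $G$ is itself a piece. It is not homogeneous. Otherwise it would preserve the rational projective connection coming from $D$. This connection would be the standard one both in $z$ and in $w$, which is impossible.
\end{remark}

\section{An algebraic set-up}\label{s2}

Let $W\subset\Aut(\bar K/\C)$ be compact and open. It has an open normal subgroup contained in $U$. Artin's theorem, applied to the finite quotient, shows that $K_W$ is a function field in one variable and that $W=\Gal(\bar K/K_W)$.

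Let ${\cal X}$ be the set of places of $\bar K$ over $\C$. Let $\pi_W:{\cal X}\to X_W$ be the restriction map, and put $\pi=\pi_U$. The fibres of $\pi_W$ are the $W$-orbits. Denote by $D_\xi$ the stabilizer of $\xi\in{\cal X}$ in $G$. For compact open subgroups $W'\subset W\subset G$,
\begin{equation}\label{ram}
\text{the ramification index of }X_{W'}\to X_W\text{ at }\pi_{W'}(\xi)\text{ is }[D_\xi\cap W:D_\xi\cap W'].
\end{equation}

For $h\in\Aut(\bar K/\C)$ put
$$C_h=\{(\pi(\xi),\pi(h^{-1}\xi))\mid \xi\in{\cal X}\}.$$
This is a curve. Its function field is the composite of $K$ and $hK$, so its normalization is $X_{U\cap hUh^{-1}}$. Every embedding $K\to\bar K$ over $\C$ extends to an automorphism of $\bar K$. Hence every curve has the form $C_h$, and it determines the double coset $UhU$. We choose $a_i$ with $C_i=C_{a_i}$.

\begin{lemma}\label{l1}
\begin{enumerate}
\item The classes of $R$ are the images of the $G$-orbits in ${\cal X}$. The curves contained in $R$ are the $C_h$ with $h\in G$.
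\item The point $\pi(\xi)$ is periodic if and only if $D_\xi$ is noncompact.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement about classes holds because $U$ is transitive on the fibres of $\pi$. Thus $R=\bigcup_{h\in G}C_h$. This is a countable union, so it contains no other curves. Further, $(\pi(\xi),\pi(\xi))\in C_h$ if and only if $h\in UD_\xi U$. The closed subgroup $D_\xi$ is compact exactly when it meets finitely many double cosets.
\end{proof}

The same formulas, with $H$ and $W$ in place of $G$ and $U$, define the relation of $H$ on $X_W$. If $\Omega\subset X$ is an open union of classes, then ${\cal Y}=\pi^{-1}(\Omega)$ is $G$-invariant. We put $\Omega_W=\pi_W({\cal Y})$. The open sets $\Omega$ and $\Omega_W$ have a common finite covering $\Omega_{U\cap W}$, branched at finitely many points. Therefore $\Omega_W$ is of finite type if $\Omega$ is. Also, an invariant meromorphic function on $\Omega$ induces one on $\Omega_W$.

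\begin{lemma}\label{l2}
Suppose that $R$ is discrete on $\Omega$, and let $Q\subset\Omega$ be compact. Then the set of $h\in G$ for which $C_h$ meets $Q\times Q$ is compact. In particular, no point of $\Omega$ is periodic.
\end{lemma}

\begin{proof}
The set $\{F(x)=F(x')\}$ is an analytic subset of $\Omega\times\Omega$ of pure dimension $1$. Only finitely many of its irreducible components meet $Q\times Q$. For $h\in G$, the set $C_h\cap(\Omega\times\Omega)$ is a union of such components, and a component lies in at most one $C_h$. So the set in question is a finite union of double cosets of $U$.
\end{proof}

\section{Splitting along critical points}\label{s3}

In this section we prove Theorem \ref{t3}. Put ${\cal Y}=\pi^{-1}(\Omega)$.

Let ${\cal C}$ be the graph with vertex set $G/U$ and edges $\{hU,ha_iU\}$, where $h\in G$ and $1\le i\le r$. It is connected and locally finite, and $G$ is transitive on its vertices. Write $v_0$ for the vertex $U$. For a vertex $v=hU$ and a place $\xi$ put
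$$U_v=hUh^{-1},\qquad x_v(\xi)=\pi(h^{-1}\xi),\qquad I(\xi,v)=D_\xi\cap U_v .$$
An edge $\{v,w\}$ is {\em critical for $\xi$} if $I(\xi,v)\ne I(\xi,w)$.

\begin{lemma}\label{l3}
There is a number $k$ such that at most $k$ edges are critical for any one place $\xi\in{\cal Y}$.
\end{lemma}

\begin{proof}
For an edge $\{v,w\}$, the surface $X_{U_v\cap U_w}$ is the normalization of some $C_i$, with projections induced by $x_v$ and $x_w$. Suppose that neither $x_v(\xi)$ nor $x_w(\xi)$ is a critical point. Then (\ref{ram}) gives
$$I(\xi,v)=D_\xi\cap U_v\cap U_w=I(\xi,w).$$
So there are no critical edges unless the class of $\pi(\xi)$ contains a critical point.

If it does, then $D_\xi$ is compact, by the hypothesis and Lemma \ref{l1}. For each point $b$ of the class, the set $\{v\mid x_v(\xi)=b\}$ is one $D_\xi$-orbit, hence finite. Thus $\xi$ has finitely many critical edges. Their number depends only on the $G$-orbit of $\xi$, and only finitely many orbits lie over classes of critical points.
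\end{proof}

The {\em boundary} of a set of vertices is the set of edges joining it to its complement. A {\em half-tree} is one of the two components obtained by deleting an edge from a tree. We use the structure trees of Dicks and Dunwoody.

\begin{thmA}[{\cite[Theorem II.2.20]{DD}; see also \cite{TW}}]
Let a group $G$ act on a connected locally finite graph, transitively on the vertices, and let $k\geq1$. There are a $G$-tree $T$ with finitely many orbits of edges and an equivariant map $\varphi$ from the vertices of the graph to the vertices of $T$ with the following properties.
\begin{enumerate}
\item The preimage of each half-tree has a finite nonempty boundary. An edge stabilizer of $T$ has finite index in the stabilizer of the corresponding boundary.
\item Every set of vertices with at most $k$ boundary edges is a finite Boolean combination of preimages of half-trees.
\end{enumerate}
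\end{thmA}

Apply this to ${\cal C}$ with the number $k$ of Lemma \ref{l3}. The edge stabilizers are compact. They are open, because an element fixing the endpoints of all boundary edges of a set preserves the set. So $T$ is a splitting of $R$.

The pieces of any splitting are open and compactly generated. Indeed, in each vertex group of the quotient graph of groups one can choose a compactly generated open subgroup containing the adjacent edge groups, in such a way that these subgroups and the stable letters generate $G$. By the normal form theorem, the chosen subgroups are the whole vertex groups.

Fix a vertex $t$ of $T$ whose stabilizer $H$ is noncompact. Put $V=H\cap U$ and $M=Hv_0=H/V$. The set $M$ is infinite. Since $H$ is compactly generated, we can make $M$ the vertex set of a connected locally finite $H$-invariant graph. Distances in $M$ refer to this graph.

\begin{lemma}\label{l4}
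For each $\xi\in{\cal Y}$ there is a subgroup $J_\xi\subset H$ such that the set
$$M_\xi=\{v\in M\mid I(\xi,v)\ne J_\xi\}$$
is finite. For $h\in H$ we have $J_{h\xi}=hJ_\xi h^{-1}$ and $M_{h\xi}=hM_\xi$. The pairs $(\xi,v)$ with $v\in M_\xi$ form finitely many $H$-orbits.
\end{lemma}

\begin{proof}
Let $e$ be an edge of $T$ at $t$. Suppose that $\varphi(v)$ and $\varphi(v')$ both lie beyond $e$, where $v,v'\in M$. An element of $H$ taking $v$ to $v'$ fixes $t$, and therefore fixes $e$. The stabilizer of $e$ is compact, so only finitely many points of $M$ are mapped beyond $e$. Hence the preimage of any half-tree meets $M$ in a finite or cofinite set. By Theorem A the same is true for any set with at most $k$ boundary edges.

By Lemma \ref{l3}, the function $v\mapsto I(\xi,v)$ on the connected graph ${\cal C}$ has finitely many level sets, each with at most $k$ boundary edges. Exactly one of them is cofinite in $M$. Let $J_\xi$ be the corresponding value. Equivariance is clear.

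The group $J_\xi$ fixes every point of $\varphi(M\setminus M_\xi)$. This set either equals $\{t\}$ or has points beyond two different edges at $t$. In both cases $J_\xi$ fixes $t$, so $J_\xi\subset H$.

Finally, if $M_\xi\neq\emptyset$, then $I(\xi,v)\ne I(\xi,w)$ for some edge $\{v,w\}$ of $M$. There are finitely many $H$-orbits of edges. For a fixed edge, (\ref{ram}) shows that $\xi$ lies over a ramification point of one of the maps from $X_{U_v\cap U_w}$ to $X_{U_v}$ and $X_{U_w}$. Such places form finitely many orbits of $U_v\cap U_w$, hence finitely many orbits of its open subgroup $U_v\cap U_w\cap H$. Since each $M_\xi$ is finite, the last assertion follows.
\end{proof}

\begin{lemma}[First group-theoretic lemma]\label{g1}
Let a topological group $H$ act on a connected locally finite graph $M$ with compact open vertex stabilizers. Let $S\subset H$ be invariant under conjugation and inversion. Suppose that for each $\sigma\in S$ the set of vertices moved by $\sigma$ has diameter at most $d$. Then the closure of the subgroup generated by $S$ is compact.
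\end{lemma}

This lemma is proved in Section \ref{s6}.

\begin{proof}[Proof of Theorem \ref{t3}]
The group $J_\xi$ fixes $M\setminus M_\xi$ pointwise. By Lemma \ref{l4} the sets $M_\xi$ have bounded diameter. So Lemma \ref{g1} shows that the groups $J_\xi$, $\xi\in{\cal Y}$, topologically generate a compact normal subgroup $N_0\subset H$. Put $W_0=VN_0$. This is a compact open subgroup of $H$.

Consider the image of $D_\xi\cap W_0$ in the profinite group $W_0/N_0$. It is finite, because for $v\in M\setminus M_\xi$ the open subgroup $D_\xi\cap W_0\cap U_v=J_\xi$ lies in $N_0$.

Suppose that $v_0\notin M_\xi$ and that $X_V\to X_{W_0}$ is unramified at $\pi_V(\xi)$. Then $D_\xi\cap W_0=D_\xi\cap V=J_\xi$, and the image is trivial. By Lemma \ref{l4}, the remaining places $\xi\in{\cal Y}$ form finitely many $V$-orbits.

The images therefore form finitely many conjugacy classes of finite subgroups of $W_0/N_0$. Choose an open normal subgroup $W/N_0$ that meets all of them trivially. Then $D_\xi\cap W\subset N_0$ for all $\xi\in{\cal Y}$. Since $N_0$ is normal in $H$ and ${\cal Y}$ is invariant, we obtain
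\begin{equation}\label{et}
D_\xi\cap hWh^{-1}=D_\xi\cap W\qquad(\xi\in{\cal Y},\ h\in H),
\end{equation}
both sides being $D_\xi\cap N_0$. By (\ref{ram}), this says precisely that $H$ is \'etale over $\Omega$.
\end{proof}

\section{Uniformization of the pieces}\label{s4}

Let $H$ be a noncompact piece and let $W$ satisfy (\ref{et}). Put $N=\bigcap_{h\in H}hWh^{-1}$. The group $H/N$ acts on $H/W$. Let $O$ be a component of $\Omega_W$, let $u:D\to O$ be its universal covering, and let $\Delta\subset\Aut D$ be the deck group.

\begin{proposition}\label{p1}
Suppose that $\Omega_W$ has finitely many components. There are a group $\Lambda$ with $\Delta\subset\Lambda\subset\Aut D$ and a homomorphism $\rho:\Lambda\to H/N$ such that:
\begin{enumerate}
\item $\Lambda$ has finitely many orbits on $H/W$, and the stabilizer of the point $W$ is $\Delta$;
\item $u(z)$ and $u(z')$ are equivalent under $H$ if and only if $z'\in\Lambda z$;
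\item $\Delta$ is commensurated by $\Lambda$ and has infinite index in it.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be the fixed field of $N$. It is a Galois extension of $K_W$ with group $W/N$, and $H/N$ acts on it faithfully. By (\ref{et}) we have $D_\xi\cap W\subset N$ for $\xi\in{\cal Y}$. So $E$ is unramified over $\Omega_W$. As $D$ is simply connected, $u^*:K_W\to\M(D)$ extends to an embedding $\iota:E\to\M(D)$.

For $h\in H$, the restriction of $\iota h$ to $K_W$ is $u_h^*$ for a holomorphic map $u_h:D\to X_W$. This map is the lift of $u$ to $X_{W\cap hWh^{-1}}$ determined by $\iota$, followed by the second projection. Both projections are unramified over $\Omega_W$. Hence $u_h$ is a universal covering of some component $O_h$ of $\Omega_W$.

For $\lambda\in\Aut D$ and $\psi\in\M(D)$ write $\lambda_*\psi=\psi\circ\lambda^{-1}$. Let $\Lambda$ consist of those $\lambda$ for which
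$$\lambda_*\iota=\iota\rho(\lambda)\quad\text{with some }\rho(\lambda)\in H/N .$$
The element $\rho(\lambda)$ is unique, $\Lambda$ is a group, and $\rho$ is a homomorphism.

Suppose that $u_h=u_{h'}\circ\lambda^{-1}$, where $\lambda\in\Aut D$. The embeddings $\iota h$ and $\lambda_*\iota h'$ of $E$ agree on $K_W$. Since $E/K_W$ is Galois, $\lambda_*\iota h'=\iota hw$ for some $w\in W$. Thus
\begin{equation}\label{key}
u_h=u_{h'}\circ\lambda^{-1}\quad\Longrightarrow\quad\lambda\in\Lambda\ \text{ and }\ \rho(\lambda)h'W=hW .
\end{equation}
Such a $\lambda$ exists whenever $O_h=O_{h'}$. So $\Lambda$ has finitely many orbits on $H/W$. Taking $h=h'=1$, we see that $\Delta$ lies in $\Lambda$ and fixes $W$. Conversely, $\rho(\lambda)\in W/N$ implies $u\circ\lambda^{-1}=u$. This proves 1.

Evaluation at $z\in D$ defines a place of $E$. Extend it to $\xi\in{\cal X}$. Then $u_h(z)=\pi_W(h^{-1}\xi)$, so the class of $u(z)$ is $\{u_h(z)\mid h\in H\}$. If $u_h(z)=u(z')$, then $O_h=O$. By (\ref{key}), $u_h=u\circ\lambda^{-1}$ with $\lambda\in\Lambda$, and so $z'\in\Lambda z$. Conversely, $u\circ\lambda^{-1}=u_{\rho(\lambda)}$ for $\lambda\in\Lambda$. This proves 2.

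The stabilizers in $H$ of the points of $H/W$ are commensurable with each other. The same is then true in $\Lambda$. Since $H/W$ is infinite, 3 follows from 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\Sigma$ be the union of the finite classes that contain critical points. It is a finite set. Apply Theorem \ref{t3} to $\Omega=X\setminus\Sigma$. For a noncompact piece $H$, the set $\Omega_W$ is the complement of a finite set, so it is connected. By Proposition \ref{p1}, $H$ is homogeneous.

Suppose now that $R$ is discrete on some open set. Then $\Lambda$ preserves a nonconstant meromorphic function on a nonempty invariant open subset of $D$. Hence $\Lambda$ is discrete in $\Aut D$ and acts discontinuously on that subset.

A lattice has finite index in any discrete group containing it. This excludes $D=\HH$. If $D=\C$ and $\Delta\neq1$, the translations in $\Lambda$ form a nonzero discrete group, which is preserved by the linear parts of the elements of $\Lambda$. So these linear parts form a finite group. If $\Delta$ had rank $2$, it would have finite index in $\Lambda$. Thus it has rank $1$. The linear parts preserve ${\bf Q}\Delta$, so they equal $\pm1$, and $\Delta$ is normal in $\Lambda$.

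In all the remaining cases, therefore, $\Omega_W$ is $\CP$, $\C$ or $\C^*$, and the relation on it is the orbit relation of the M\"obius group $\Lambda/\Delta$. Each curve of the relation is then the graph of a M\"obius transformation. This means that $W$ is normal in $H$, and $H/W=\Lambda/\Delta$ is Kleinian.
\end{proof}

\section{Domains of finite type}\label{s5}

In the following lemma, $H$ is a noncompact, compactly generated, totally disconnected locally compact group. We fix a compact open subgroup $W$ and put $N=\bigcap_h hWh^{-1}$.

\begin{lemma}[Second group-theoretic lemma]\label{g2}
Let $\Lambda$ be a discrete group of orientation-preserving isometries of $D=\C$ or $D=\HH$. Let $\Lambda\to H/N$ be a homomorphism under which $\Lambda$ has finitely many orbits on $H/W$. If $D=\HH$, assume that the stabilizers in $\Lambda$ are finite. Then one of the following holds:
\begin{enumerate}
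\item $H$ acts on a tree with finitely many orbits of edges and compact open vertex stabilizers;
\item $\Lambda\backslash D$ is compact, and $H$ has a compact open normal subgroup with quotient virtually a closed surface group.
\end{enumerate}
If $D=\HH$ and $\Lambda\backslash D$ is compact, then 2 holds.
\end{lemma}

This lemma is also proved in Section \ref{s6}.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $R$ be discrete on $\Omega$, which is of finite type. By Lemma \ref{l2}, Theorem \ref{t3} applies to $\Omega$. Let $H$ be a noncompact piece. Since $\Omega_W$ is of finite type, Proposition \ref{p1} applies, and $\Delta$ is finitely generated.

The infinite group $\Lambda$ preserves a nonconstant meromorphic function on all of $D$. So it is discrete and its orbits have no accumulation points in $D$. In particular $D\ne\CP$, and if $D=\C$ then $\Lambda$ consists of isometries.

Suppose that $D=\HH$. We claim that $\Delta=1$. Otherwise $\Delta$ is infinite and has a nonempty limit set $L$. This set is $\Lambda$-invariant, because $\Lambda$ commensurates $\Delta$. If $L$ has at most two points, then $\Lambda$ is virtually cyclic. If it has more, then $\Lambda$ acts on the convex hull of $L$, where the finitely generated group $\Delta$ has finite covolume. In both cases $[\Lambda:\Delta]<\infty$, contrary to Proposition \ref{p1}. This proves the claim. So Lemma \ref{g2} applies to every noncompact piece.

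{\bf Case 1.} {\em Every noncompact piece satisfies 1 of Lemma \ref{g2}.} Replace each vertex of $T$ by the tree on which its stabilizer acts. An edge stabilizer of $T$ is compact, so it fixes a vertex in each of the two adjacent trees. We can therefore attach the edges of $T$ equivariantly. The result is a splitting with compact pieces, and $R$ is free.

{\bf Case 2.} {\em Some piece $H$ satisfies 2 of Lemma \ref{g2}.} We show first that $[G:H]<\infty$. Put ${\cal O}=\pi_W^{-1}(O)$. Since $\Lambda\backslash D$ is compact, Proposition \ref{p1} gives a compact set $Q\subset\Omega$ such that ${\cal O}\subset H\pi^{-1}(Q)$. Enlarge $Q$ so that it meets every component of $\Omega$. Let $\Phi\subset G$ be the compact set given by Lemma \ref{l2}.

Let $\gamma\in G$. The map $\xi\mapsto\pi(\gamma\xi)$ induces a finite map $X_{W\cap\gamma^{-1}U\gamma}\to X$. It sends each component of $\Omega_{W\cap\gamma^{-1}U\gamma}$ onto a component of $\Omega$. So $\pi(\gamma{\cal O})$ contains a component of $\Omega$, and hence meets $Q$. Thus there are $h\in H$ and $\xi$ such that both $\pi(\xi)$ and $\pi(\gamma h\xi)$ lie in $Q$. This gives $(\gamma h)^{-1}\in\Phi$. Therefore $G=\Phi^{-1}H$. As $H$ is open, it has finite index.

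Let $N'$ be the compact open normal subgroup of $H$ provided by Lemma \ref{g2}. The intersection $N''$ of its finitely many conjugates is compact, open and normal in $G$. The infinite group $G/N''$ acts faithfully on $X_{N''}$, and it preserves a nonconstant meromorphic function on $\Omega_{N''}$. So it is discrete in $\Aut X_{N''}$ and discontinuous on $\Omega_{N''}$. A surface of positive genus has a compact automorphism group, hence $X_{N''}=\CP$ and $R$ is Kleinian.

By Selberg's lemma, $H/N''$ has a torsion-free subgroup of finite index. This subgroup embeds in $H/N'$ with finite index. So $G/N''$ is virtually a closed surface group.

The two alternatives exclude each other. In the second $G$ is one-ended, whereas a free relation has a compact group or a group with more than one end.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Automorphic functions show that $R$ is discrete on $\Omega$. Over $\Omega$ each $C_h$ is a union of graphs of automorphisms, so $G$ itself is \'etale over $\Omega$, with $W=U$. In Proposition \ref{p1} we have $D=\HH$ and $\Delta=1$. The group $\Lambda$ has the same orbits as the given Fuchsian group, so it is discrete and cocompact. Apply the last assertion of Lemma \ref{g2}, and then Case 2 above with $H=G$.
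\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Suppose that the relation is not Kleinian. By Theorem \ref{t1} it is free. The groups $\Gal(\bar K/\M(Y_i))$ generate $G$. Any two of them lie in a compact group, so they have a common fixed vertex. Finitely many pairwise intersecting subtrees have a common vertex. Hence $G$ fixes a vertex and is compact, and its fixed field is not $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
In case 2 of Theorem \ref{t1} the surface has genus $1$, since otherwise a free subgroup of the Kleinian group would lift to a discrete free subgroup of $G$. In case 1, the group $G$ acts properly on a tree, and by ping-pong it preserves a vertex, a line or an end.

If it fixes a vertex, then $R$ is finite. If it preserves a line and is noncompact, then the kernel of the action on the line is compact, open and normal, with virtually cyclic quotient. As in Case 2 above, $R$ is then Kleinian.

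In the remaining case $G$ fixes an end. Choose a hyperbolic element $a$ of minimal translation length that translates towards this end. Let $W\supset U$ be the stabilizer of a vertex of its axis sufficiently near the end. Then $W\subset aWa^{-1}$ and $G=\langle W,a\rangle$. So $aK_W\subset K_W$, and the relation on $X_W$ is generated by an endomorphism. Its degree is at least $2$, since otherwise $G$ would preserve the axis. The surface $X_W$ is not a torus, because the grand orbits would then be dense. Hence $X_W=\CP$.
\end{proof}

\section{Proof of the group-theoretic lemmas}\label{s6}

The first proof uses the rearrangement of factors familiar from Dietzmann's lemma.

\begin{proof}[Proof of Lemma \ref{g1}]
Fix a vertex $v$, and let $B$ be the ball of radius $d$ about $v$. An element of $S$ that moves $v$ fixes every vertex outside $B$, so it preserves $B$.

Let $w=\sigma_m\cdots\sigma_1v$ with $\sigma_j\in S$. After deleting some factors, we may assume that $\sigma_j$ moves $\sigma_{j-1}\cdots\sigma_1v$ for each $j$. Put
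$$\tau_j=(\sigma_{j-1}\cdots\sigma_1)^{-1}\sigma_j(\sigma_{j-1}\cdots\sigma_1).$$
Then $\tau_j\in S$, each $\tau_j$ moves $v$, and $\sigma_m\cdots\sigma_1=\tau_1\tau_2\cdots\tau_m$. Hence $w\in B$. So the subgroup generated by $S$ lies in finitely many cosets of the compact stabilizer of $v$.
\end{proof}

For the second lemma we need two known results. In both, $H$ is a compactly generated totally disconnected locally compact group. It acts on a connected locally finite graph $M$, transitively on the vertices and with compact open stabilizers.

\begin{thmB}[\cite{Tr}]
If $M$ has polynomial growth, then $H$ has a compact open normal subgroup containing the kernel of the action on $M$.
\end{thmB}

\begin{thmC}[\cite{KM}]
If $M$ is quasi-isometric to a tree, then $H$ acts on a tree with finitely many orbits of edges and compact open vertex stabilizers.
\end{thmC}

The cocompact hyperbolic case below is a known rigidity property of surface groups; compare \cite{BFS}. We include its short proof.

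\begin{proof}[Proof of Lemma \ref{g2}]
Make $M=H/W$ a connected locally finite $H$-invariant graph.

Let $D=\C$. Then $\Lambda$ is finitely generated and virtually abelian of rank at most $2$. Choose a finite set $P$ of representatives of the $\Lambda$-orbits on $M$, and a finite set $\Theta\subset\Lambda$ containing $1$ such that all neighbors of points of $P$ lie in $\Theta P$. The $n$-neighborhood of $P$ lies in $\Theta^nP$, so $M$ has polynomial growth.

Let $N'$ be the subgroup given by Theorem B. The image of $\Lambda$ has finite index in the infinite group $H/N'$, so $H/N'$ is virtually ${\bf Z}$ or virtually ${\bf Z}^2$. In the first case $M$ is quasi-isometric to a line, and Theorem C gives 1. In the second case $\Lambda$ has rank $2$, and 2 holds.

Let $D=\HH$. The group $\Lambda$ acts on $M$ with finite stabilizers and finitely many orbits. So it is finitely generated and quasi-isometric to $M$. If $\Lambda$ is not cocompact in $\HH$, it is virtually free, and Theorem C gives 1.

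If $\Lambda$ is cocompact, then $M$ is a Gromov hyperbolic graph whose boundary is a circle, and $H$ acts continuously on this circle. A compact group of homeomorphisms of the circle is conjugate to a subgroup of $O(2)$. The image of $W$ is also profinite, so it is finite. Hence the kernel $N'$ of the action of $H$ on the circle is open.

Three distinct boundary points determine a nonempty bounded set of vertices, namely the approximate centers of the corresponding ideal triangle. The group $N'$ preserves this set, so it is compact. Finally, $\Lambda\to H/N'$ has finite kernel and its image has finite index. As $\Lambda$ is virtually a closed surface group, so is $H/N'$. Thus 2 holds.
\end{proof}

\end{document}
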